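\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\End}{{\rm End}\,}

\title{Spinor bundles and the Kuga-Satake correspondence\\ for surfaces with $p_g=q=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
Let $S$ be a surface with $p_g=q=2$ such that $H^1(S,\alpha)=0$ for every nontrivial $\alpha\in{\rm Pic}^0(S)$. We prove that the Kuga-Satake correspondence of the Hodge structure of $K3$ type carried by $S$ is algebraic, and that the Chow motive of $S$ is of abelian type. We first show that the monodromy of the Albanese cover is automatically invariant under $-1$. We then perform the Kuga-Satake construction over the moduli space of rank one connections on $S$, and show that its Fourier transform is supported on a curve.
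\end{abstract}

\section{Introduction}
Let $T$ be a polarized rational Hodge structure of weight $2$ with $h^{2,0}=1$. Kuga and Satake \cite{KS} attach to it an abelian variety $KS(T)$ and an embedding
$$\kappa:T\hookrightarrow H^1(KS(T),\Q)^{\otimes 2}\subset H^2(KS(T)\times KS(T),\Q).$$
When $T$ lies in the cohomology of a smooth projective variety, one says that its Kuga-Satake correspondence is algebraic if $\kappa$ is induced by an algebraic cycle, as the Hodge conjecture requires. Voisin \cite{voisin} proved this for hyper-K\"ahler manifolds of generalized Kummer type, using work of O'Grady and Markman. In that case a factor of $KS(T)$ is already visible as an intermediate Jacobian. In the case we study here, it has to be constructed.

Let $S$ be a smooth complex projective surface with $p_g=q=2$, and let $a:S\rightarrow A$ be its Albanese map. We assume that
\begin{equation}\label{hyp}
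H^1(S,\alpha)=0\quad\mbox{for all nontrivial }\alpha\in{\rm Pic}^0(S).
\end{equation}
This rules out a fibration over a curve of genus $2$, so $a$ is surjective. The Hodge structure
$$T(S):={\rm Ker}\,\big(a_*:H^2(S,\Q)_{\rm tr}\rightarrow H^2(A,\Q)\big)$$
then has $h^{2,0}=1$. Our main result is the following.

\begin{theo}\label{main}
Let $S$ be a surface with $p_g=q=2$ satisfying (\ref{hyp}). Then

(1) The Kuga-Satake correspondence of $T(S)$ is algebraic.

(2) The rational Chow motive of $S$ is a direct summand of a sum of motives of blown-up products of two curves. In particular, it is of abelian type and finite dimensional in the sense of Kimura.
\end{theo}

We make no assumption on $K_S^2$, on the degree of $a$, or on the Mumford-Tate group of $T(S)$, and we use no classification. Condition (\ref{hyp}) means that $a_*\omega_S/\cO_A$ is the Fourier-Mukai transform of a line bundle. It holds for the double covers of principally polarized abelian surfaces branched along a smooth curve in $|2\Theta|$, for the triple covers of Chen and Hacon \cite{CH}, and for the quadruple covers of Penegini and Polizzi \cite{PP}.

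\begin{coro}\label{corointro}
Let $S$ be as in Theorem \ref{main}.

(1) If $z_1,z_2,z_3$ are $0$-cycles of degree $0$ on $S$ with trivial Albanese class, then
$$\sum_{\sigma\in\mathfrak{S}_3}{\rm sgn}(\sigma)\,z_{\sigma(1)}\times z_{\sigma(2)}\times z_{\sigma(3)}=0\quad{\rm in}\ {\rm CH}_0(S^3).$$

(2) The Tate conjecture holds for every model of $S$ over a finitely generated subfield of $\C$.
\end{coro}

Point (1) is Voisin's conjecture on $0$-cycles of self-products \cite{voisinzero} for these surfaces.

Theorem \ref{main} is a case of a statement about pieces of the cohomology of arbitrary covers of abelian surfaces. Let $Y$ be a smooth projective surface with a faithful action of a finite group $G$. Let $f:Y\rightarrow A$ be a $G$-invariant morphism to an abelian surface, with $Y/G\rightarrow A$ birational. Let $W$ be a rational representation of $G$ with an invariant positive definite form $\langle\,,\,\rangle$. It defines a local system $\VV$ on a dense open set of $A$. We put
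$$F=(f_*\omega_Y\otimes W)^G,\qquad T=(H^2(Y,\Q)_{\rm tr}\otimes W)^G,\qquad h(Y,W)=(h(Y)\otimes W)^G.$$
The sheaf $F$ and the Hodge structure $T$ depend only on $\VV$. Cup-product and $\langle\,,\,\rangle$ give a form $(\,,\,)$ on $T$.

\begin{theo}\label{general}
Assume that for every $\alpha\in{\rm Pic}^0(A)$,
\begin{equation}\label{hypF}
h^0(A,F\otimes\alpha)=1,\qquad h^1(A,F\otimes\alpha)=h^2(A,F\otimes\alpha)=0.
\end{equation}
Then the Kuga-Satake correspondence of $T$ is algebraic, and $h(Y,W)$ is a direct summand of a sum of motives of blown-up products of two curves.
\end{theo}

Let us explain the proof. Twisting $\VV$ by a rank one connection on $A$ gives cohomology with Hodge numbers $(1,r,1)$. Poincar\'e duality relates it to the twist by the inverse connection, so there is at first no quadratic form, and hence no Clifford algebra. In Section \ref{secsym} we show that (\ref{hypF}) forces $\VV$ to be invariant under $-1$, which supplies the form. In Section \ref{secspin} we construct the associated spinor bundle. Its Hodge filtration has only two steps, and this forces its Fourier transform, a complex of $\cD$-modules on $A$, to be supported on a curve. In Section \ref{secalg} we show that Clifford multiplication comes from a correspondence with a product of two covers of this curve.

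The Kuga-Satake correspondence is known to be algebraic for abelian surfaces \cite{morrison}, for double planes branched along six lines \cite{paranjape}, and for the $K3$ surfaces associated with varieties of generalized Kummer type \cite{floccari}, \cite{FF}. A proof for all $K3$ surfaces was announced in \cite{openai} and then withdrawn. The Hodge structure $T(S)$ was studied by Commelin and Penegini \cite{CP}, who related it to $K3$ surfaces and proved the Tate and Mumford-Tate conjectures for several families. The Fourier-Mukai description of $F$ is due to Chen and Hacon \cite{CH}. The idea of treating representations of an orthogonal group as sheaves on $A$ comes from the convolution formalism of Kr\"amer and Weissauer \cite{KW}, and the use of $\lambda$-connections follows Schnell \cite{schnell}.

Our results do not settle the Kuga-Satake conjecture for general $K3$ surfaces. Nor do they cover the surfaces with $p_g=q=2$ for which (\ref{hyp}) fails, as this condition is used in both Sections \ref{secsym} and \ref{secspin}.

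\section{Symmetry of the monodromy}\label{secsym}
We keep the notation of Theorem \ref{general} and assume (\ref{hypF}). We write $\hA={\rm Pic}^0(A)$, $\iota=-{\rm Id}_A$ and $d=\dim W={\rm rk}\,F$.

By (\ref{hypF}), the Fourier-Mukai transform of $F$ is a line bundle $L$ on $\hA$. By Mukai's inversion theorem \cite{mukai}, $\iota^*F$ is the transform of $L$, which sits in degree $2$. Hence $\chi(L)=d>0$, $L^{-1}$ is ample, and $F$ is a simple vector bundle. Its pull-back by the isogeny $\phi_L$, which has degree $d^2$, is a sum of $d$ line bundles numerically equivalent to $L^{-1}$ \cite[Proposition 3.11]{mukai}. It follows that
\begin{equation}\label{FF}
h^0(A,F\otimes F)=4d,\qquad H^i(A,F\otimes F)=0\quad{\rm for}\ i>0.
\end{equation}
Composing $f$ with a translation multiplies $L$ by an arbitrary element of ${\rm Pic}^0(\hA)$, so we may assume that $L$ is symmetric. Then $\iota^*F\cong F$. As $F$ is simple, $\iota$ lifts to an involution $\tau$ of $F$.

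When $d=1$, the next lemma is the classical fact that theta functions of second order are even.

\begin{lemm}\label{parity}
The involution $\tau$ acts as $+1$ on $H^0(A,{\rm Sym}^2F)$ and as $-1$ on $H^0(A,\bigwedge^2F)$.
\end{lemm}
\begin{proof}
Compose $\tau\otimes\tau$ with the exchange of the two factors of $F\otimes F$. This gives an involution lifting $\iota$, whose trace at each of the $16$ fixed points $x$ is ${\rm Tr}(\tau_x^2)=d$. By the holomorphic Lefschetz formula and (\ref{FF}), its trace on $H^0(A,F\otimes F)$ is $16d/4=4d$. It is therefore the identity on this space.
\end{proof}

\begin{prop}\label{sym}
Over a dense open set of $A$, $\iota$ lifts to an isometric involution of $\VV_\C$.
\end{prop}
\begin{proof}
By Grauert-Riemenschneider vanishing and duality,
\begin{equation}\label{dual}
F^\vee=(Rf_*\cO_Y\otimes W)^G.
\end{equation}
Local sections $u,v$ of $F^\vee$ are thus equivariant $W_\C$-valued functions on $Y$. Invariant regular functions and $1$-forms on $Y$ descend to regular ones on $A$, so we can define
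$$s(u,v)=\langle u,v\rangle\in\cO_A,\qquad b(u,v)=\langle du,v\rangle\in\Omega^1_A.$$
The pairing $b$ is $\cO_A$-linear in $v$, and for $\varphi\in\cO_A$ we have
\begin{equation}\label{leibniz}
b(\varphi u,v)=\varphi\, b(u,v)+s(u,v)\,d\varphi,\qquad b(u,v)+b(v,u)=d\,s(u,v).
\end{equation}
By Lemma \ref{parity}, $s\in H^0(A,{\rm Sym}^2F)$ is $\tau$-invariant. Hence $b'(u,v):=\iota^*b(\tau u,\tau v)$ also satisfies (\ref{leibniz}). The difference $b-b'$ is then $\cO_A$-bilinear and alternating, that is,
$$b-b'\in H^0(A,\textstyle\bigwedge^2F)\otimes H^0(A,\Omega^1_A).$$
It is anti-invariant by construction. But the involution acts as $-1$ on both factors, hence trivially on their tensor product. Thus $b=b'$.

Where $f$ is finite \'etale, $F^\vee$ is the flat bundle $(\VV\otimes\cO,\nabla)$, the form $s$ is nondegenerate, and $b(u,v)=s(\nabla u,v)$. Since $\tau$ preserves $s$ and $b$, it preserves $\nabla$.
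\end{proof}

Let $U\subset A$ be a sufficiently small dense open set on which $\iota$ acts freely. Then $\VV_\C$ descends to $U/\iota$. Let $\widetilde{G}$ be the image of $\pi_1(U/\iota)$ in $O(W_\C)\times\{\pm1\}$, where the second factor records the cover $U\rightarrow U/\iota$. This group is finite, and the kernel of $\widetilde{G}\rightarrow\{\pm1\}$ is the monodromy group of $\VV$. From now on $G$ denotes this kernel, and $Y$ denotes an equivariant smooth projective model, mapping to $A$, of the associated $\widetilde{G}$-cover of $U/\iota$. This changes neither $F$ nor $T$, and it multiplies $(\,,\,)$ by a positive constant. We fix $g\in\widetilde{G}\setminus G$. It satisfies $f\circ g=-f$.

\section{The spinor bundle and its Fourier transform}\label{secspin}
\subsection{An orthogonal vector bundle}
For $\alpha\in\hA$, put $H^{p,q}(\alpha)=(H^q(Y,\Omega^p_Y\otimes f^*\alpha)\otimes W)^G$. By (\ref{hypF}) and (\ref{dual}), we have $H^{0,0}(\alpha)=H^{0,1}(\alpha)=0$ and $h^{0,2}(\alpha)=1$. Hodge symmetry for unitary local systems and Serre duality then give, for all $\alpha$,
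\begin{equation}\label{hodge}
H^{p,q}(\alpha)=0\quad{\rm if}\ p+q\neq2,\qquad h^{2,0}(\alpha)=h^{0,2}(\alpha)=1.
\end{equation}

A $\lambda$-connection on $\alpha$, for $\lambda\in\C$, is a $\C$-linear map $\nabla:\alpha\rightarrow\Omega^1_A\otimes\alpha$ such that $\nabla(\varphi u)=\varphi\nabla u+\lambda\, d\varphi\otimes u$. On an abelian variety it is automatically integrable. The pairs $(\lambda,\nabla)$ form a vector bundle $E$ of rank $3$ on $\hA$, which is an extension
$$0\rightarrow V\otimes\cO_{\hA}\rightarrow E\stackrel{\lambda}{\rightarrow}\cO_{\hA}\rightarrow0,\qquad V=H^0(A,\Omega^1_A).$$
Let $\pi:X\rightarrow\hA$ be the $\PP^2$-bundle of lines in $E$. The section $\lambda$ of $\cO_X(1)$ vanishes along $D=\hA\times\PP(V)$. The complement $A^\natural=X\setminus D$ is the moduli space of line bundles with connection on $A$. We denote by $o\in A^\natural$ the trivial connection, and by $\cP$ any pull-back of the normalized Poincar\'e bundle.

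The universal $\lambda$-connection gives a complex on $Y\times X$ with $\cO_X$-linear differentials,
$$\mathcal{C}:\quad\cP(-1)\rightarrow\Omega^1_Y\otimes\cP\rightarrow\Omega^2_Y\otimes\cP(1),$$
placed in degrees $0,1,2$. By (\ref{hodge}), the complex $(R{\rm pr}_{X*}\mathcal{C}\otimes W)^G$ is a vector bundle $H$ placed in degree $2$, and its formation commutes with base change. The Hodge filtration of $H$ has graded pieces $\pi^*H^{2,0}(1)$, $\pi^*H^{1,1}$ and $\pi^*H^{0,2}(-1)$. Since line bundles on $\PP^2$ have no $H^1$, on each fiber of $\pi$ we get
\begin{equation}\label{split}
H_{\mid\PP^2}\cong\cO(1)\oplus\cO^{r}\oplus\cO(-1).
\end{equation}

The normalized trivialization of $\cP\otimes\iota^*\cP$ is horizontal and $\iota$-invariant. We can therefore define
$$q:H\otimes H\rightarrow\cO_X,\qquad q(x,y)=\int_Y\langle x,g^*y\rangle,$$
where $g$ acts on both $Y$ and $W_\C$. The form $q$ is symmetric, because $g^2\in G$ and the classes have even degree. It is nondegenerate, because on the graded pieces of the Hodge filtration it is Serre duality composed with the isomorphism $g^*$.

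This construction applies equally to the map $nf:Y\rightarrow A$, for any $n\geq1$. The effect is to pull back $(H,q)$ by a self-map of $X$ which covers multiplication by $n$ on $\hA$, preserves $D$, and is an isomorphism on the fibers of $\pi$.

\begin{prop}\label{spinor}
After replacing $f$ by $nf$ for a suitable $n$, there exist a nonzero vector bundle $\Sigma$ on $X$ and a morphism $c:H\rightarrow\End\Sigma$ with $c(v)^2=q(v,v)\,{\rm Id}$, such that:

(i) $\End\Sigma$ is a direct summand of a finite sum of tensor powers of $H$.

(ii) On each fiber of $\pi$, $\Sigma$ restricts to $\cO(-1)^e\oplus\cO(-2)^e$.

(iii) $\det\Sigma$ is numerically trivial on $\hA\times\{\omega\}$, for every $\omega\in\PP(V)$.
\end{prop}
\begin{proof}
Let $H'$ be the orthogonal sum of $H$ and of one or two copies of $\cO_X$, each generated by a section of square $-1$, so that $H'$ has odd rank. Let $e_0$ be one of these sections. The even Clifford algebra $C^+(H')$ is an Azumaya algebra on $X$. As a vector bundle it is isomorphic to $\bigoplus_i\bigwedge^{2i}H'$. The map $c(v)=ve_0$ satisfies $c(v)^2=q(v,v)$.

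The group ${\rm Br}(X)={\rm Br}(\hA)$ is a quotient of $H^2(\hA,\Q/\mathbb{Z})$, on which multiplication by $n$ on $\hA$ acts as $n^2$. So for a suitable $n$ we have $C^+(H')=\End\Sigma$ for a vector bundle $\Sigma$, and (i) holds.

On a fiber of $\pi$, (\ref{split}) gives $H'=\cO(1)\oplus\cO^{r'}\oplus\cO(-1)$ with $r'$ odd. For degree reasons, $\cO(1)$ is orthogonal to $\cO(1)\oplus\cO^{r'}$. The constant form on $\cO^{r'}$ is thus nondegenerate. Its orthogonal complement has rank $2$ and contains the isotropic subbundle $\cO(1)$, so it is the hyperbolic plane $\cO(1)\oplus\cO(-1)$. Hence $C^+(H')\cong\End(\cO^e\oplus\cO(1)^e)$ on the fiber, with $e=2^{(r'-1)/2}$. A vector bundle is determined by its endomorphism algebra up to a twist by a line bundle. We thus get (ii) after twisting $\Sigma$ by a power of $\cO_X(1)$.

Finally, replacing $n$ by $2en$ makes the class of $\det\Sigma_{\mid\hA\times\{\omega\}}$ divisible by ${\rm rk}\,\Sigma=2e$ in ${\rm NS}(\hA)$. A twist by a line bundle from $\hA$ then gives (iii), and does not affect (i) or (ii).
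\end{proof}

We fix such an $n$, and write $f$ for $nf$ until the end of Section \ref{seccurves}. The bundle $\Sigma'=\Sigma^\vee(-3)$ also satisfies (i), (ii) and (iii). It coincides with $\Sigma^\vee$ on $A^\natural$.

\subsection{The support of the Fourier transform}
We first study $\Sigma$ along $D$. Consider the following complex on $A\times\PP(V)$, where the direct image is taken along $\hA$:
$$\cG=R{\rm pr}_{A\times\PP(V)*}(\Sigma_{\mid D}\otimes\cP^{-1})[2].$$

\begin{lemm}\label{infinity}
The complex $\cG$ is a sheaf, whose support has dimension at most $1$.
\end{lemm}
\begin{proof}
Write $H_\omega$ and $\Sigma_\omega$ for the restrictions to $\hA\times\{\omega\}$. Up to a shift, $H_\omega$ is the Fourier-Mukai transform of
$$N_\omega=\big(Rf_*(\Omega^\bullet_Y,\,f^*\omega\wedge)\otimes W\big)^G.$$
This complex is supported on the image of the zero locus of $f^*\omega$. A curve in this zero locus lies in the ramification divisor of $f$. It is either contracted, or mapped onto a translate of an elliptic curve tangent to ${\rm Ker}\,\omega$. So $N_\omega$ has finite support, except for finitely many $\omega\in\PP(V)$.

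Suppose first that $N_\omega$ has finite support. Then $H_\omega$ is an iterated extension of line bundles in ${\rm Pic}^0(\hA)$, and by (i) so is $\End\Sigma_\omega$. By (iii), $\Sigma_\omega$ is then slope semistable with numerically trivial Chern classes. By \cite[Theorem 2]{simpson} it is an iterated extension of irreducible unitary flat bundles. These have rank $1$ since $\pi_1(\hA)$ is abelian. Thus $H^*(\hA,\Sigma_\omega\otimes\cP_x^{-1})=0$ for all but finitely many $x\in A$.

Suppose next that $\omega$ is one of the exceptions. There is then an elliptic quotient $p:A\rightarrow B$ with connected fibers, such that $p({\rm Supp}\,N_\omega)$ is finite. The restriction of $H_\omega$ to a translate $\alpha+\widehat{B}\subset\hA$ is the transform of $Rp_*(N_\omega\otimes\alpha)$. It is therefore an iterated extension of line bundles of degree $0$, taken from a finite set independent of $\alpha$. By (i) the same holds for $\End\Sigma_\omega$. So $\Sigma_\omega$ is semistable of degree $0$ on $\alpha+\widehat{B}$, and the differences of its Jordan-H\"older factors lie in a fixed finite subset of ${\rm Pic}^0(\widehat{B})=B$. By (iii), the sum of these factors is independent of $\alpha$. Hence the factors themselves lie in a fixed finite set. If $p(x)$ avoids this set, $\Sigma_\omega\otimes\cP_x^{-1}$ has no cohomology on any translate of $\widehat{B}$, and hence none on $\hA$.

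This proves that $\dim{\rm Supp}\,\cG\leq1$. Locally, $\cG$ is a complex of vector bundles in degrees $-2,-1,0$ on a smooth threefold, and it is exact outside codimension $2$. The acyclicity lemma of Peskine and Szpiro shows that it has cohomology only in degree $0$.
\end{proof}

We use the theorem of Laumon \cite{laumon} and Rothstein \cite{rothstein}; see also \cite{schnell}. Twisted de Rham cohomology defines an equivalence
$$\Phi:D^b_{\rm coh}(\cD_A)\rightarrow D^b_{\rm coh}(\cO_{A^\natural}).$$
The derived fiber of $\Phi(M)$ at $(\alpha,\nabla)$ is the hypercohomology of the de Rham complex of $M\otimes\alpha$, this complex being placed in degrees $-2,-1,0$. The complex of $\cO_A$-modules underlying $\Phi^{-1}(\mathcal{F})$ is $R{\rm pr}_{A*}(\mathcal{F}\otimes\cP^{-1})[2]$. The convolution $M*M'$ is the direct image of $M\boxtimes M'$ by the sum map, and
$$\Phi(M*M')=\Phi(M)\otimes^L\Phi(M').$$
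If $\delta_x$ is the simple $\cD$-module supported at $x\in A$, then $\Phi(\delta_x)$ is a line bundle, and $\Phi(\delta_0)=\cO_{A^\natural}$.

We put $\cA=\Phi^{-1}(\Sigma_{\mid A^\natural})$ and $\cA'=\Phi^{-1}(\Sigma^\vee_{\mid A^\natural})$.

\begin{prop}\label{support}
The complexes $\cA$ and $\cA'$ have cohomology only in degrees $0$ and $1$. In degree $0$ it is supported on a curve, and in degree $1$ on a finite set.
\end{prop}
\begin{proof}
The cohomology sheaves of $\cA$ are the direct limits of those of the complexes
$$\cA_k=R{\rm pr}_{A*}(\Sigma(kD)\otimes\cP^{-1})[2],\qquad k\geq0.$$
By (ii) we have $R\pi_*\Sigma=0$. Since $\cP$ comes from $A\times\hA$, this gives $\cA_0=0$. The cone of $\cA_{k-1}\rightarrow\cA_k$ is $R{\rm pr}_{A*}(\cG\otimes\cO_{\PP(V)}(k))$. By Lemma \ref{infinity}, it lives in degrees $0$ and $1$ and is supported on a curve independent of $k$. In degree $1$ it is supported on the finite set of $x$ such that $\{x\}\times\PP(V)\subset{\rm Supp}\,\cG$. The statement for $\cA$ follows by induction on $k$. For $\cA'$ we use $\Sigma'$.
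\end{proof}

\section{Algebraicity of the Kuga-Satake correspondence}\label{secalg}
\subsection{Clifford multiplication comes from a product of curves}\label{seccurves}
Let $M=(f_+\cO_Y\otimes W)^G$, so that $\Phi(M)=H_{\mid A^\natural}$. A generically finite map of surfaces is semismall, so the decomposition theorem \cite{BBD} gives
$$M=K\oplus M_0.$$
Here $M_0$ is a sum of modules $\delta_x$, and $K$ is the minimal extension of the local system $[n]_*\VV_\C$. The module $K$ is semisimple, and all its simple summands have support $A$. In particular $K*\delta_x$, which is a translate of $K$, has no nonzero morphism to $\delta_0$. The decomposition $H_{\mid A^\natural}=\Phi(K)\oplus\Phi(M_0)$ is therefore orthogonal, and $q$ is nondegenerate on $\Phi(K)$.

The restriction of $c$ to $\Phi(K)$ corresponds to a morphism
$$c_K:K\rightarrow\cA*\cA'.$$
Since $c$ is injective, $c_K$ is nonzero on every simple summand of $K$.

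\begin{prop}\label{curves}
There exist smooth projective curves $C,C'$, possibly disconnected, finite morphisms $\nu:C\rightarrow A$ and $\nu':C'\rightarrow A$, and morphisms
$$u:\nu_+\cO_C\rightarrow\cA,\qquad u':\nu'_+\cO_{C'}\rightarrow\cA',\qquad\tilde{c}:K\rightarrow\nu_+\cO_C*\nu'_+\cO_{C'}$$
such that $c_K=(u*u')\circ\tilde{c}$.
\end{prop}

We first prove two claims.

\begin{claim}\label{nopoints}
The modules $\mathcal{H}^0\cA$ and $\mathcal{H}^0\cA'$ have no nonzero section with finite support.
\end{claim}
\begin{proof}
By Kashiwara's equivalence, such a section of $\mathcal{H}^0\cA$ gives a nonzero morphism $t:\delta_x\rightarrow\cA$. The composite
$$\Phi(K)\otimes\Phi(\delta_x)\rightarrow H\otimes\Sigma\stackrel{c}{\rightarrow}\Sigma$$
corresponds to a morphism $K*\delta_x\rightarrow\cA$, which is zero by Proposition \ref{support}. Thus $c(v)\circ\Phi(t)=0$ for all local sections $v$ of $\Phi(K)$. But $c(v)$ is invertible when $q(v,v)$ is, so $t=0$, a contradiction. For $\cA'$ we use the transpose of $c$.
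\end{proof}

\begin{claim}\label{module}
The complex $\cA*\cA'$ is a holonomic $\cD$-module placed in degree $0$.
\end{claim}
\begin{proof}
By (i), it is a direct summand of a sum of convolution powers of $M$. By the decomposition theorem for the sum maps $Y^k\rightarrow A$, it is thus a sum of complexes $N[i]$, with $N$ simple and holonomic. Each $\Phi(N)[i]$ is a summand of $\End\Sigma$, hence a nonzero vector bundle. By the generic vanishing theorem \cite{KW}, \cite{schnell}, $\Phi(N)$ is concentrated in degree $0$ on a dense open set. So $i=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{curves}]
Choose a curve $\Gamma\subset A$ containing the supports of $\cA$ and $\cA'$. By Proposition \ref{support} and Kashiwara's equivalence, there is a finite set $\Delta$ such that $\Gamma^0=\Gamma\setminus\Delta$ is smooth, and such that on $A\setminus\Delta$ the complexes $\cA,\cA'$ are the direct images of coherent $\cD$-modules $\cL,\cL'$ on $\Gamma^0$.

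At each generic point of $\Gamma$, take the sum of all submodules of $\cL$ of finite rank which become trivial over a finite extension of the function field. It has finite rank, since $\cL$ is noetherian. After enlarging $\Delta$, this defines a submodule $\cL_{\rm fin}\subset\cL$ which is a flat bundle trivialized by a finite \'etale cover of $\Gamma^0$. Let $\cB$ be its minimal extension to a $\cD$-module on $A$.

Let $j:A\setminus\Delta\rightarrow A$ be the inclusion. By Claim \ref{nopoints}, $\mathcal{H}^0\cA$ embeds in $j_*j^*\mathcal{H}^0\cA$. Its intersection with the direct image of $\cL_{\rm fin}$ agrees with $\cB$ outside $\Delta$, hence contains $\cB$. This gives a morphism $\cB\rightarrow\mathcal{H}^0\cA\rightarrow\cA$. As $\cL_{\rm fin}$ is trivialized by a finite cover, $\cB$ is a direct summand of some $\nu_+\cO_C$, and we obtain $u$. We define $\cL'_{\rm fin}$, $\cB'$ and $u'$ in the same way.

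Over a small dense open set $U'\subset A$, the sum map $m:\Gamma\times\Gamma\rightarrow A$ is finite \'etale, its source lies in $\Gamma^0\times\Gamma^0$, and $\cA*\cA'=m_*(\cL\boxtimes\cL')$. By adjunction, $c_K$ gives a horizontal map
\begin{equation}\label{adj}
m^*K\rightarrow\cL\boxtimes\cL'\quad{\rm on}\ m^{-1}(U').
\end{equation}
We show that its image lies generically in $\cL_{\rm fin}\boxtimes\cL'_{\rm fin}$. Consider a component $\Gamma_1\times\Gamma_2$ which dominates $A$, and on which the target is generically nonzero. By Claim \ref{module}, $\cL_{\mid\Gamma_1}$ and $\cL'_{\mid\Gamma_2}$ have finite rank. The image $\xi$ of a local flat section of $m^*K$ is algebraic, in the sense that its coordinates in a rational frame are algebraic functions. Write
$$\xi=\sum_k\xi_k\boxtimes\xi'_k,$$
where the $\xi_k$ are linearly independent local flat sections of $\cL$, and the $\xi'_k$ are linearly independent local flat sections of $\cL'$. Restrict $\xi$ to $\Gamma_1\times\{y\}$ for a general $y$, and apply linear forms on the fiber $\cL'_y$. This shows that each $\xi_k$ is algebraic, hence is a section of $\cL_{\rm fin}$. By symmetry, each $\xi'_k$ is a section of $\cL'_{\rm fin}$.

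After shrinking $U'$, the restriction of $c_K$ to $U'$ thus factors through $\cB*\cB'$. By the decomposition theorem for $C\times C'\rightarrow A$, the complex $\cB*\cB'$ is a sum of shifted simple modules. So the factorization extends to a morphism
$$\tilde{c}:K\rightarrow\cB*\cB'\subset\nu_+\cO_C*\nu'_+\cO_{C'}.$$
By Claim \ref{module}, $c_K-(u*u')\circ\tilde{c}$ is a morphism of $\cD$-modules, and it vanishes on $U'$. It is zero because $K$ has no nonzero quotient with smaller support.
\end{proof}

Let $\mu=\nu+\nu':C\times C'\rightarrow A$, so that the target of $\tilde{c}$ is $\mu_+\cO_{C\times C'}$. To pass from morphisms of $\cD$-modules to cycles, we use the following standard fact.

\begin{lemm}\label{cycles}
Let $\rho:P\rightarrow A$ and $\rho':P'\rightarrow A$ be morphisms from smooth projective varieties of pure dimensions $k$ and $k'$. Assume that $\dim P\times_AP'\leq(k+k')/2$. Then every morphism $\rho_+\cO_P\rightarrow\rho'_+\cO_{P'}$ acts on cohomology as an algebraic cycle with complex coefficients.
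\end{lemm}
\begin{proof}
By the Riemann-Hilbert correspondence and \cite[Section 8.6]{CG}, these morphisms form the space $H_{k+k'}(P\times_AP',\C)$, and they act on cohomology as correspondences. Under our assumption, this space is spanned by the classes of the irreducible components of dimension $(k+k')/2$.
\end{proof}

If $N$ is a weight $1$ Hodge substructure of the cohomology of a curve or an abelian variety, we use a polarization to view $\End N$ inside the degree $2$ cohomology of its square. It then makes sense to call a map $T\rightarrow\End N$ algebraic. By the Lefschetz $(1,1)$-theorem, this property is preserved by composition on either side with morphisms of weight $1$ Hodge structures.

\begin{prop}\label{clifford}
There exist a nonzero polarizable effective rational Hodge structure $N$ of weight $1$ and an algebraic map $\gamma:T\rightarrow\End N$ such that $\gamma(v)^2=(v,v)\,{\rm Id}_N$. The same holds with $(\,,\,)$ replaced by any nonzero rational multiple.
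\end{prop}
\begin{proof}
We take fibers at $o$, where $H_o=(H^2(Y,\C)\otimes W)^G$. By Lemma \ref{cycles} with $P$ a point, $\Phi(M_0)_o$ is spanned by algebraic classes. These are $q$-orthogonal to $T_\C$, so $T_\C\subset\Phi(K)_o$.

On $T_\C$ we have $q(x,y)=(x,g^*y)$, where $g^*$ is a self-adjoint involution. The operator
$$\theta=\tfrac12\big((1+i)\,{\rm Id}+(1-i)\,g^*\big)$$
is self-adjoint and satisfies $\theta^2=g^*$. Hence $q(\theta x,\theta y)=(x,y)$. Moreover $\theta$ is induced by a cycle with complex coefficients. Multiplying $\theta$ by a complex scalar accounts for the last sentence of the statement.

The morphisms $u$ and $u'$ induce maps $u_o:H^1(C,\C)\rightarrow\Sigma_o$ and $u'_o:H^1(C',\C)\rightarrow\Sigma_o^\vee$. They induce zero on $H^0$ and $H^2$ of the curves, since $\Sigma$ sits in degree $0$. Taking a K\"unneth component of $\tilde{c}$, we thus get a map
$$\tilde{\gamma}:T_\C\rightarrow H^1(C,\C)\otimes H^1(C',\C),\qquad(u_o\otimes u'_o)(\tilde{\gamma}(v))=c(v).$$
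The fibers of $\mu$ have dimension at most $1$, and $f$ has only finitely many positive dimensional fibers. So $\dim Y\times_A(C\times C')\leq2$, and $\tilde{\gamma}$ is induced by a complex cycle by Lemma \ref{cycles}. Since $c(v)$ is invertible for general $v$, both $u_o$ and $u'_o$ are surjective.

The evaluation $\Sigma\otimes\Sigma^\vee\rightarrow\cO$, composed with $u*u'$, gives a morphism $\mu_+\cO_{C\times C'}\rightarrow\delta_0$. By Lemma \ref{cycles} with $P'$ a point, the pairing
$$\beta(x,y)=u'_o(y)\big(u_o(x)\big)$$
between $H^1(C,\C)$ and $H^1(C',\C)$ is induced by a divisor with complex coefficients. Contracting $\tilde{\gamma}(\theta v)$ with $\beta$, we obtain a map $\gamma_1:T_\C\rightarrow\End H^1(C,\C)$, induced by a complex cycle, such that
$$u_o\circ\gamma_1(v)=c(\theta v)\circ u_o.$$
As $u'_o$ is surjective, ${\rm Ker}\,u_o$ is the left kernel of $\beta$. By semisimplicity of polarizable Hodge structures, it is the kernel of an idempotent $\epsilon\in{\rm End}_{\rm Hdg}(H^1(C,\Q))\otimes\C$. Then $u_o$ maps ${\rm Im}\,\epsilon$ isomorphically to $\Sigma_o$, and $\gamma(v):=\epsilon\gamma_1(v)\epsilon$ satisfies
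\begin{equation}\label{equations}
\epsilon^2=\epsilon\neq0,\qquad\gamma(v)=\epsilon\gamma(v)\epsilon,\qquad\gamma(v)^2=(v,v)\,\epsilon.
\end{equation}

The Hodge endomorphisms of $H^1(C,\Q)$ and the algebraic maps $T\rightarrow\End H^1(C,\Q)$ form finite dimensional $\Q$-vector spaces. Conditions (\ref{equations}) define a locally closed $\Q$-subscheme of their product. It has a complex point, hence a point $(\epsilon,\gamma)$ over a number field $k$. We take $N=\epsilon H^1(C,k)$, regarded as a rational Hodge substructure of $H^1(C,\Q)^{\oplus[k:\Q]}$.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{general}]
Let $(N,\gamma)$ be as in Proposition \ref{clifford}, and let $\sigma$ generate $T^{2,0}$. The endomorphisms $\gamma(\sigma)$ and $\gamma(\overline{\sigma})$ have types $(1,-1)$ and $(-1,1)$, and their anticommutator is a nonzero scalar. Hence
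$$N^{1,0}={\rm Im}\,\gamma(\sigma).$$
The same formula describes the Kuga-Satake Hodge structure on the Clifford algebra ${\rm Cliff}(T)$, with $T$ acting by left multiplication (see \cite[Section 2]{voisin}). Every ${\rm Cliff}(T)$-linear map between such modules is therefore a morphism of Hodge structures.

The module $N'=(N,\gamma)\oplus(N,-\gamma)$ is faithful. Indeed its annihilator is a proper $\mathbb{Z}/2$-graded two-sided ideal, and ${\rm Cliff}(T)$ is simple as a graded algebra. Since ${\rm Cliff}(T)$ is semisimple, it is a direct summand of a power of $N'$ as a left module, hence also as a Hodge structure. Left multiplication $T\rightarrow\End{\rm Cliff}(T)$ is thus algebraic.

The Kuga-Satake embedding sends $v$ to the endomorphism $x\mapsto vxv_0$ of the even Clifford algebra, where $v_0\in T$ is a fixed nonisotropic vector. Right multiplication by $v_0$, the inclusion of the even part and the projection onto it are morphisms of weight $1$ Hodge structures. So $\kappa$ is algebraic.

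We now turn to the motive, and go back to the original map $f$. Since $\tilde{c}$ is nonzero on each simple summand of $K$, the local system $[n]_*\VV_\C$ embeds in $\mu_*\C$ over a dense open set. Let $C_1,C'_1$ be the pull-backs of $C,C'$ by $[n]:A\rightarrow A$, and let $\mu_1:C_1\times C'_1\rightarrow A$ be the sum map. Then $C_1\times C'_1$ is a finite \'etale cover of the pull-back of $\mu$ by $[n]$. Over a dense open set we get
$$\VV_\C\subset[n]^*[n]_*\VV_\C\subset[n]^*\mu_*\C\subset\mu_{1*}\C.$$

Let $P_j$ be the components of $C_1\times C'_1$ which dominate $A$. Choose a Galois extension of $\C(A)$, with group $\Pi$, which contains $\C(Y)$ and the fields $\C(P_j)$. Let $Z$ be an equivariant smooth projective model of it, mapping to $Y$ and to the $P_j$. Let $\Pi_j\subset\Pi$ be the subgroup corresponding to $P_j$. The inclusion above shows that $W$ is a direct summand of $\bigoplus_j\Q[\Pi/\Pi_j]$; this holds over $\Q$ because it holds over $\C$. Therefore $h(Y,W)$ is a summand of $(h(Z)\otimes W)^\Pi$, which is a summand of
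$$\bigoplus_jh(Z)^{\Pi_j}=\bigoplus_jh(Z/\Pi_j).$$
The motive of the quotient surface $Z/\Pi_j$ is a summand of the motive of any desingularization, and such a desingularization is a blow-up of the product of curves $P_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y$ be an equivariant smooth model of the Galois closure of $a$, mapping to $S$. Let $G_S\subset G$ be the subgroup corresponding to $S$, and write $\Q[G/G_S]=\Q\oplus W$, with its standard form. Then $T=T(S)$, the form $(\,,\,)$ is a positive multiple of the intersection form, and $Ra_*\omega_S=\cO_A\oplus F$.

By Serre duality, (\ref{hyp}) and the equality $q(S)=2$, the sheaves $F\otimes\alpha$ have no higher cohomology for any $\alpha\in{\rm Pic}^0(A)$. Their Euler characteristic is $\chi(\cO_S)=1$. So (\ref{hypF}) holds, and Theorem \ref{general} gives (1).

The motive $h(S)$ is a summand of $h(Y)^{G_S}=h(Y)^G\oplus h(Y,W)$. In the notation of the last proof, $h(Y)^G$ is a summand of $h(Z)^{\Pi_j}$ for any $j$. This gives (2). Finite dimensionality follows from \cite{kimura}.
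\end{proof}

\begin{proof}[Proof of Corollary \ref{corointro}]
The transcendental motive of $S$ (see \cite{KMP}) splits as $t_2(A)\oplus t$, where $t$ has realization $T=T(S)$. The rational Albanese kernel of $S$ is ${\rm CH}^2(t_2(A))\oplus{\rm CH}^2(t)$.

By the proof of Theorem \ref{general}, the map
$$\textstyle\bigwedge^2T\rightarrow\End{\rm Cliff}(T),\qquad v\wedge w\mapsto vw-wv,$$
is algebraic, and it is injective. It is therefore the realization of a morphism of Chow motives
$$\textstyle\bigwedge^2t\rightarrow h(C_0\times C_0)\otimes\mathbb{L}$$
for a suitable curve $C_0$, where $\mathbb{L}$ is the Lefschetz motive. Both sides are of abelian type. For such motives homological and numerical equivalence agree \cite{lieberman}, the resulting category is semisimple \cite{jannsen}, and homologically trivial endomorphisms are nilpotent \cite{kimura}. So this morphism is split injective, and
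$${\rm CH}^4(\textstyle\bigwedge^2t)\subset{\rm CH}^3(C_0\times C_0)_\Q=0.$$
Thus $z\times z'=z'\times z$ for $z,z'\in{\rm CH}^2(t)$. The same identity is known for $t_2(A)$ \cite[Example 4.40]{voisinbook}.

Expand the alternating product in (1) along the two summands. Each term has two factors in the same summand, so it vanishes with rational coefficients. The product has trivial Albanese class, so it vanishes integrally by Roitman's theorem.

Point (2) follows from Theorem \ref{main}(2) and from Faltings' theorem \cite{faltings} for divisors on products of curves. Indeed all the correspondences involved are defined over a finitely generated field, and the Tate conjecture may be checked after a finitely generated extension of the ground field.
\end{proof}

\end{document}
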